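\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\FP}{\mathrm{FP}}
\title{On Non-Uniform Lattices of Right-Angled Buildings\\
{\large and an $\ell^2$-obstruction to finiteness properties of lattices}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

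\begin{abstract}
We determine which regular right-angled buildings of large thickness admit a finitely presented non-uniform lattice and, for every $n$, which admit one of type $\FP_n(\Q)$. The answer depends only on the complements of simplices in the nerve. In each of these buildings we construct a non-uniform lattice and compute all of its finiteness properties. This gives hyperbolic right-angled buildings with finitely presented non-uniform lattices, and others with non-uniform lattices of type $\FP_3$ but no finitely presented ones. The rational upper bound comes from a theorem on general contractible complexes, proved in the appendix, which applies below the dimension bound of Gandini \cite{Ga}.
\end{abstract}

\section{Introduction}

A uniform lattice of a locally finite CAT(0) complex has every finiteness property. Non-uniform lattices behave very differently: on a tree they are never finitely generated \cite{BL}. What happens in higher dimensions is among the questions in the survey of Farb, Hruska and Thomas \cite{FHT}, and Gandini \cite{Ga} singles out the computation of the homological finiteness length of non-uniform lattices on CAT(0) polyhedral complexes as an open problem. We study this problem for right-angled buildings.

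To be precise, let $L$ be a finite flag simplicial complex with vertex set $S$, and let $q\ge2$. We write $X(L,q)$ for the right-angled building with nerve $L$ in which every panel has $q$ chambers, and $\Aut(X(L,q))$ for its group of type-preserving automorphisms. The building is a CAT(0) cube complex of dimension $\dim L+1$. We ask for the best finiteness properties that a non-uniform lattice of this group can have.

The closest earlier results are the following.
\begin{itemize}
\item A non-uniform lattice of a $d$-dimensional contractible locally finite complex is not of type $\FP_d$ (see \cite{Ga}).
\item Irreducible non-uniform $S$-arithmetic lattices of a $d$-dimensional Euclidean building are of type $F_{d-1}$ and not $\FP_d$ (see \cite{St,BW,BKW}). Among right-angled buildings this concerns only products of trees.
\item Twin buildings give lattices with good finiteness properties under sphericity assumptions on the Weyl group (see \cite{Ab}), which infinite right-angled Coxeter groups do not satisfy.
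\item A non-uniform lattice of $X(L,q)$ with a strict fundamental domain is not finitely generated (see \cite{TW}).
\end{itemize}
To our knowledge, no finitely presented non-uniform lattice of an irreducible right-angled building was known. We show that for large $q$ the question is governed by the following subcomplexes rather than by the dimension.

\begin{defn}
A \emph{puncture} of $L$ is a full subcomplex $L-\rho$ spanned by the vertices outside a simplex $\rho$. The empty simplex is allowed, so $L$ is one of its own punctures.
\end{defn}

The connectivity of the punctures is the connectivity at infinity of the right-angled Coxeter group of $L$ (see \cite{DM}). Our main theorem is the following.

\begin{thm}[Finiteness properties of non-uniform lattices]\label{main}
Let $L$ be a finite flag complex which is not a simplex, let $q\ge4^{|S|}$, and let $X=X(L,q)$.
\begin{enumerate}
\item $\Aut(X)$ has a finitely presented non-uniform lattice if and only if every puncture of $L$ is simply connected.
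\item For $n\ge1$, $\Aut(X)$ has a non-uniform lattice of type $\FP_n(\Q)$ if and only if every puncture of $L$ is $(n-1)$-acyclic over $\Q$.
\end{enumerate}
\end{thm}

Our interest is in $n\ge2$, but the proof is the same for $n=1$. The existence statements are all witnessed by a single lattice, which satisfies an analogue of the theorem of Bestvina and Brady \cite{BB}. Throughout, $\Bbbk$ denotes $\Z$ or a field.

\begin{thm}\label{exist}
For $L$ and $q$ as above there is a non-uniform lattice $\Gamma_L\le\Aut(X)$ such that, for all $n\ge1$ and all $\Bbbk$:
\begin{enumerate}
\item $\Gamma_L$ is of type $F_n$ if and only if every puncture is $(n-1)$-connected;
\item $\Gamma_L$ is of type $\FP_n(\Bbbk)$ if and only if every puncture is $(n-1)$-acyclic over $\Bbbk$.
\end{enumerate}
\end{thm}

Our proof of the local-to-global lemma follows Lazarovich's work on regular cube complexes \cite{La}. He enumerates the vertices of a CAT(0) cube complex so that the earlier neighbours of each vertex lie in a single cube. Partial maps can then be extended one step at a time, and this shows that suitable complexes are determined by their links. The lemma lets us glue chambers freely and recognize the universal cover as $X$. We choose the gluing so that a cusp carries an ordering which resembles such an enumeration in reverse: the \emph{later} neighbours of a chamber lie in the directions of one simplex. By a similar induction, we extend cycles, in place of maps, while keeping them away from the cusps of an arbitrary lattice.

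The paper is organized as follows.

In Section 2 we fix notation, prove the local-to-global lemma, and describe the arithmetic lattice from which $\Gamma_L$ is built.

In Section 3 we prove Theorem \ref{exist}.

In Section 4 we prove the extension property for cycles.

In Section 5 we prove Theorem \ref{main}, give examples, and say what remains open.

In the appendix we show that a finitely supported $n$-cocycle which is non-trivial in reduced $\ell^2$-cohomology rules out non-uniform lattices of type $\FP_n(\Q)$. This holds for every contractible locally finite complex with a cocompact automorphism group.

\section{Preliminaries}

\subsection{Punctures and basic definitions}

Let $A$ be the graph product, along the $1$-skeleton of $L$, of groups $A_s\cong\Z/q$, $s\in S$. For $J\subseteq S$ let $A_J=\langle A_s\mid s\in J\rangle$. We recall the following from \cite{Gr} and \cite[Chapter 18]{Da}.
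\begin{itemize}
\item Each $g\in A$ has a reduced word, unique up to shuffling commuting syllables. Its length is $|g|$. The set $\In(g)$ of types of syllables that can be shuffled to the end is a simplex. Each coset $gA_J$ has a unique shortest element $g_0$, and $|g_0a|=|g_0|+|a|$ for $a\in A_J$.
\item The \emph{chambers} are the elements of $A$, the \emph{$J$-residues} are the cosets $gA_J$, and the \emph{$s$-panels} are the cosets $gA_s$. A residue is \emph{spherical} if its type is a simplex.
\item The complex $X=X(L,q)$ is the order complex of the poset of spherical residues. It is locally finite, and it subdivides a CAT(0) cube complex. The group $\Aut(X)$ consists of the permutations of the chambers that preserve the partition into $s$-panels for each $s$.
\end{itemize}

Let $K$ be the order complex of the poset of simplices of $L$, including $\emptyset$. It is a cone. The spherical residues containing a chamber $C$ span a copy $K_C$ of $K$ in $X$. For a simplex $\rho$, let $K^\rho\subset K$ be spanned by the simplices $\tau\not\subseteq\rho$. The map $\tau\mapsto\tau\setminus\rho$ is a deformation retraction of $K^\rho$ onto the subdivided puncture $L-\rho$.

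For a chain $\zeta$ in $K$ and a function $\varphi$ on the chambers, put
\[
\varphi\cdot\zeta=\sum_C\varphi(C)\,\zeta_C ,
\]
where $\zeta_C$ is the copy of $\zeta$ in $K_C$. The coefficient of a simplex $R_0\subset\dots\subset R_j$ in $\partial(\varphi\cdot\zeta)$ is the corresponding coefficient of $\partial\zeta$ multiplied by $\sum_{C\in R_0}\varphi(C)$. Hence:
\begin{itemize}
\item[$(*)$] Suppose that $\varphi$ sums to zero on each $s$-panel with $s\in J$, and that $\tau_0\cap J\neq\emptyset$ for each simplex $\tau_0\subset\dots\subset\tau_j$ occurring in $\partial\zeta$. Then $\varphi\cdot\zeta$ is a locally finite cycle.
\end{itemize}

For a spherical residue $R$, let $X^R\subset X$ be spanned by the spherical residues that are not contained in $R$. It contains $K_D$ for every chamber $D\notin R$.

\begin{lem}\label{retract}
Let $R$ be the $\rho$-residue of a chamber $C$, where $\rho$ is a simplex. There is a map $\Phi:X^R\to L-\rho$ whose restriction to $K_C\cap X^R=K^\rho$ is $\tau\mapsto\tau\setminus\rho$. If $J$ is a full subcomplex of $L-\rho$, then $\Phi$ sends the residues contained in the $J$-residue of $C$ into $J$.
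\end{lem}
\begin{proof}
We may take $C=1$. Let $\Out(g)$ be the set of $t\notin\rho$ such that, in some reduced word for $g$, the first syllable with type outside $\rho$ has type $t$. Two such syllables can be shuffled past each other, so $\Out(g)$ is a simplex of $L-\rho$. It is non-empty when $g\notin R$. It depends only on the types of the syllables of $g$, and it can only grow when a reduced word is prolonged on the right.

For a spherical residue $R'\not\subseteq R$ put $\Phi(R')=\bigcup_{g\in R'}\Out(g)$. This is equal to $\Out(g)$ for any longest $g\in R'$, so it is a non-empty simplex of $L-\rho$. The map $\Phi$ preserves inclusions and has the stated properties.
\end{proof}

For $\Gamma\le\Aut(X)$ with finite chamber stabilizers and a $\Gamma$-invariant set $\mathcal A$ of chambers, put $\vol(\mathcal A)=\sum_{C\in\Gamma\backslash\mathcal A}1/|\Gamma_C|$. Such a group is a lattice exactly when the set of all chambers has finite volume, and it is uniform exactly when there are finitely many orbits of chambers (see \cite{BL,TW}).

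We use Brown's criterion \cite[Theorems 2.2 and 3.2]{Br}; it is stated there over $\Z$, and the proof over a field is the same. Let $X_1\subseteq X_2\subseteq\cdots$ exhaust $X$ by $\Gamma$-invariant cocompact subcomplexes. Then $\Gamma$ is of type $\FP_n(\Bbbk)$ if and only if for each $j<n$ and each $\ell$ the map $\tilde H_j(X_\ell;\Bbbk)\to\tilde H_j(X_{\ell'};\Bbbk)$ vanishes for some $\ell'$. If the $X_\ell$ are connected, then $\Gamma$ is finitely presented if and only if the same holds for $\pi_1$. Recall also that $F_1$ is equivalent to $\FP_1(\Bbbk)$, and that for $n\geq 2$ type $F_n$ means finitely presented and $\FP_n(\Z)$.

\subsection{Induction on the chambers of a right-angled building}

\begin{defn}
A \emph{local system} is a set $\C$ with equivalence relations $\sim_s$, $s\in S$, satisfying the following for each simplex $\tau$. Every class of the relation generated by the $\sim_s$, $s\in\tau$, is isomorphic to $\{1,\dots,q\}^\tau$, where $\sim_s$ changes only the coordinate $s$. We call these classes \emph{$\tau$-residues}, and write $|\C|$ for the order complex of the poset of pairs (simplex $\tau$, $\tau$-residue).
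\end{defn}

An isomorphism between two $\tau$-residues is determined by its restrictions to the panels through one chamber, and these restrictions can be prescribed freely. The next lemma is a form of the uniqueness of regular right-angled buildings \cite{Bo,HP}. We prove it by the induction of \cite[Section 3]{La}.

\begin{lem}\label{cover}
Every component of $|\C|$ has universal cover $X$, and the covering map preserves types.
\end{lem}
\begin{proof}
Choose $F(1)\in\C$. We define $F$ on $B_j=\{g\mid |g|\le j\}$ by induction, with the following property: for each spherical residue $R$, the map $F|_{R\cap B_j}$ extends to an isomorphism $F_R$ of $R$ onto a residue of the same type. If the shortest element of $R$ has length less than $j$, then $F_R$ is unique.

Let $|g|=j+1$. All longest elements of a panel have the same set $\In$. If $\In(g)=\{s\}$, extend $F$ from the shortest element of $gA_s$ by any bijection of $gA_s$ onto the $s$-panel of its image. If $|\In(g)|\ge2$, the shortest element of $R(g)=gA_{\In(g)}$ has length less than $j$, and we put $F(g)=F_{R(g)}(g)$.

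Let $R$ be a spherical residue with shortest element $g_0$. If $|g_0|>j$ there is nothing to check. If $|g_0|=j$, then in both cases $F$ maps each panel of $R$ through $g_0$ bijectively onto a panel, so it extends over $R$. Suppose that $|g_0|<j$, and that $g=g_0a\in R$ has length $j+1$. The set $\tau$ of types in $a$ has at least two elements and lies in $\In(g)$. The maps $F_R$ and $F_{R(g)}$ agree on the panels of $g_0A_\tau$ through $g_0$, hence on $g_0A_\tau$. Thus $F(g)=F_R(g)$.

The resulting map of posets is bijective on the elements below, and on the elements above, each given element. So it induces a covering of a component of $|\C|$ by the contractible complex $X$.
\end{proof}

\subsection{An arithmetic lattice in a product of trees}

Let $r$ be the least power of $2$ with $r\ge\max(2,|S|-1)$, so that $r+1\le2|S|$. Choose distinct rational points $p_s$, $s\in S$, of the projective line over $\mathbb F_r$. Let $\mathcal R$ be the ring of rational functions with no other poles, and let $\Lambda=GL_2(\mathcal R)/\mathcal R^\times$. This group acts on the $(r+1)$-regular Bruhat--Tits tree $T_s$ at each $p_s$. Let $V_s$ be the vertex set of $T_s$ and let $V=\prod_sV_s$. The next lemma is classical (compare \cite[Chapter II]{Se} and \cite{St}).

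\begin{lem}\label{hecke}
There is a $\Lambda$-invariant function $\nu:V\to\mathbb N$ with the following properties.
\begin{enumerate}
\item $\Lambda$ is transitive on each $\nu^{-1}(j)$, with finite stabilizers of order at least $r^j$.
\item For each $u\in V$ and $s\in S$ there is a neighbour $u_s^+$ of $u_s$ such that replacing $u_s$ by $u_s^+$ increases $\nu$.
\item Let each $v_s$ be equal or adjacent to $u_s$. Then $\nu(v)\le\nu(u)+|S|$. If $\nu(u)\ge|S|$, then $\nu(v)=\nu(u)+\sum_s\beta_s(v_s)$, where $\beta_s$ is $0$ at $u_s$, is $1$ at $u_s^+$, and is $-1$ at the other $r$ neighbours of $u_s$.
\end{enumerate}
\end{lem}
\begin{proof}
Represent each $u_s$ by a lattice in $\mathbb F_r(t)^2$ over the local ring at $p_s$. With the standard lattices at all other points, this defines a rank two vector bundle $E$. Rescaling the lattices twists $E$ by a line bundle. By Grothendieck's splitting theorem $E=M\oplus N$ for line bundles with $\deg M\ge\deg N$. Put $\nu(u)=\deg M-\deg N$.

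After twisting we have $E\cong\mathcal O(j)\oplus\mathcal O$ with $j=\nu(u)$. Isomorphisms between bundles of our form are given by elements of $GL_2(\mathcal R)$, which proves transitivity. A divisor of degree zero supported on the $p_s$ is the divisor of a unit of $\mathcal R$, so the stabilizer of $u$ is $\Aut(E)/\mathbb F_r^\times$. This group is finite and contains $\operatorname{Hom}(N,M)$, of order $r^{j+1}$.

The neighbours of $u_s$ correspond to the lines in the fibre of $E$ at $p_s$. The bundle $E'$ of $v$ consists of the sections of $E$ with values in the chosen lines. Its line subbundles have degree at most $\deg M$, and $\deg E'\ge\deg E-|S|$. This gives the inequality in (3). Let $u_s^+$ correspond to the fibre of $M$. Choosing this line replaces $N$ by $N(-p_s)$, which gives (2).

If $j\ge|S|$, then by interpolation we can replace $N$ by the graph of a homomorphism $N\to M$ so that every chosen line which is not a fibre of $M$ is a fibre of $N$. Each such line then replaces $M$ by $M(-p_s)$, and the formula follows.
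\end{proof}

\section{Existence of lattices}

In this section we prove Theorem \ref{exist}. For a function $h$ on the chambers, let $\sigma(C)$ be the set of $s\in S$ such that $C$ minimizes $h$ on its $s$-panel.

\begin{defn}
Let $\Gamma\le\Aut(X)$. An unbounded $\Gamma$-invariant function $h$ from the chambers to $\mathbb N$ is an \emph{admissible height} if each sublevel set is a finite union of orbits, and there is $\ell_0$ such that:
\begin{enumerate}
\item on each spherical residue $\prod_{s\in\tau}P_s$ containing a chamber of height at least $\ell_0$, we have $h=\mathrm{const}+\sum_{s\in\tau}h_s$, where $h_s:P_s\to\{-1,0,1\}$ takes the value $-1$ at least twice;
\item $\sigma(C)$ is a simplex whenever $h(C)\ge\ell_0$.
\end{enumerate}
\end{defn}

\begin{prop}\label{construct}
If $L$ is not a simplex and $q\ge|S|2^{|S|}$, then $\Aut(X)$ has a non-uniform lattice with an admissible height.
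\end{prop}
\begin{proof}
We first construct a finite set of labels. The device is the two-player hat guessing trick, and it plays a role like that of the legal states in \cite{JNW}. Order $S$. Let $Q_s=(\Z/2)^{S\setminus\{s\}}$, a set of size $m=2^{|S|-1}$, and let $\Omega=\prod_sQ_s$. Write $\omega_{st}$ for the coordinate $t$ of $\omega_s\in Q_s$. Define $f_s:\Omega\to Q_s$ by
\[
f_s(\omega)_t=\begin{cases}
\omega_{st}&\text{if $s,t$ are adjacent},\\
\omega_{st}+\omega_{ts}&\text{if $s,t$ are not adjacent and $s<t$},\\
\omega_{st}+\omega_{ts}+1&\text{if $s,t$ are not adjacent and $s>t$}.
\end{cases}
\]
Then $f_s$ is bijective as a function of $\omega_s$, and does not depend on $\omega_t$ for $t$ adjacent to $s$. For distinct non-adjacent $s,t$ we have $f_s(\omega)_t\ne f_t(\omega)_s$. Since $L$ is flag,
\begin{equation}\label{hat}
\{s\mid f_s(\omega)=0\}\text{ is a simplex for every }\omega\in\Omega .
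\end{equation}

Next we couple the labels to the trees. Write $q=(r+1)m+b$ with $b\ge0$. Let $\vec E_s$ be the set of directed edges of $T_s$, with origin and terminus maps $o$ and $t$, and put
\[
Y_s=(\vec E_s\times Q_s)\sqcup(V_s\times\{1,\dots,b\}).
\]
Define $\pos:Y_s\to V_s$ by $\pos(e,j)=o(e)$ and $\pos(u,i)=u$. Define $a_s:Q_s\times Y_s\to V_s\times Q_s$ by
\[
a_s(f,(e,j))=\begin{cases}(t(e),j)&f=0,\\(o(e),j)&f\ne0,\end{cases}
\qquad a_s(f,(u,i))=(u,f).
\]
The fibre of $a_s$ over $(u,j)$ has $(r+1)m+b=q$ elements. Exactly one of them is positioned at each neighbour of $u$, and these have $f=0$. All the others are positioned at $u$.

Let $\C=\Omega\times\prod_sY_s$. Declare $(\omega,y)\sim_s(\omega',y')$ if the two agree except in the coordinates $\omega_s,y_s$, and
\[
a_s(f_s(\omega),y_s)=a_s(f_s(\omega'),y'_s).
\]
Let $\tau$ be a simplex and fix the coordinates indexed by $S\setminus\tau$. Then $f_s$ is a bijective function of $\omega_s$ alone for each $s\in\tau$. So each $\tau$-residue is a product of fibres $P_s$ of the maps $a_s$, and $\C$ is a local system. The group $\Lambda$ acts on $\C$ through its actions on the trees, fixing all labels. It preserves $h(\omega,y)=\nu(\pos(y))$.

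Choose a component of $\C$, and let $\Lambda_0\le\Lambda$ be its stabilizer. By Lemma \ref{cover}, $X$ is the universal cover of the corresponding component of $|\C|$. Let $\Gamma\le\Aut(X)$ be the group of all lifts of elements of $\Lambda_0$, and pull $h$ back to $X$.

The $\Gamma$-orbits of chambers inject into $\Lambda\backslash\C$. The stabilizer of a chamber is the $\Lambda$-stabilizer of its image, modulo the kernel $N_0$ of the action of $\Lambda_0$ on the component. These groups are finite by Lemma \ref{hecke}. The fibres of $\C\to V$ all have the same finite size $c$. Hence there are finitely many orbits at each height, and the total volume is at most $c\,|N_0|\sum_jr^{-j}<\infty$. Thus $\Gamma$ is a lattice.

Since $L$ is not a simplex, \eqref{hat} shows that each chamber $(\omega,y)$ has $f_s(\omega)\ne0$ for some $s$. Its $s$-panel then has a chamber positioned at every neighbour of $\pos(y_s)$. By Lemma \ref{hecke}(2) one of these is higher. So $h$ is unbounded, and $\Gamma$ is non-uniform.

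Finally take $\ell_0=2|S|$. Consider a spherical residue $\prod_{s\in\tau}P_s$ with a chamber of height at least $\ell_0$, where $P_s$ is the fibre over $(u_s,j_s)$. For $s\notin\tau$ let $u_s$ be the common position of its chambers in $V_s$. By Lemma \ref{hecke}(3), $\nu(u)\ge|S|$, and on this residue $h=\nu(u)+\sum_{s\in\tau}\beta_s\circ\pos$. Each $\beta_s\circ\pos$ takes the value $-1$ exactly $r\ge2$ times on $P_s$, and only where $f_s=0$. This gives the first condition of admissibility and, by \eqref{hat}, the second.
\end{proof}

\begin{lem}\label{order}
Let $h$ be an admissible height. The chambers can be well-ordered, with $h$ non-decreasing, so that each $C$ with $h(C)\ge\ell_0$ has a simplex $\rho(C)$ with the following property: for a simplex $\tau$, the $\tau$-residue of $C$ contains a chamber preceding $C$ if and only if $\tau\not\subseteq\rho(C)$. Moreover, every simplex occurs as $\rho(C)$ for arbitrarily high $C$.
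\end{lem}
\begin{proof}
For $h(C)\ge\ell_0$, let $\Pi(C)$ be the set of lowest chambers in the $\sigma(C)$-residue of $C$. By the first condition it is a product $\prod_{s\in\sigma(C)}M_s$ containing $C$, and $|M_s|\ge2$. If $C'\in\Pi(C)$, then $\sigma(C')\supseteq\sigma(C)$ and $h(C')=h(C)$. Hence $C\in\Pi(C')$, and by symmetry $\sigma(C')=\sigma(C)$. So the finite sets $\Pi(C)$ partition each level.

On each level list these sets in a sequence. Order each of them lexicographically, using linear orders on the $M_s$. Order the levels below $\ell_0$ by any enumeration. Let $\rho(C)$ consist of those $s\in\sigma(C)$ for which the coordinate of $C$ is first in $M_s$.

If $s\notin\rho(C)$, the $s$-panel of $C$ contains either a lower chamber or an earlier chamber of $\Pi(C)$. If $\tau\subseteq\rho(C)$, every other chamber in the $\tau$-residue of $C$ is either higher than $C$ or a later chamber of $\Pi(C)$. This proves the first assertion.

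Given a simplex $\rho$, take a lowest chamber $C_0$ in the $\rho$-residue of a very high chamber. Heights in this residue differ by at most $2|S|$, and $\rho\subseteq\sigma(C_0)$. Choose $C\in\Pi(C_0)$ whose coordinates are first exactly for $s\in\rho$. Then $\rho(C)=\rho$.
\end{proof}

We can now prove Theorem \ref{exist}. The argument is Morse theory in the style of \cite{BB}.

\begin{proof}
Let $\Gamma_L$ and $h$ be given by Proposition \ref{construct}. For $\ell\ge\ell_0$ let $X_\ell$ be the union of the $K_D$ with $h(D)<\ell$. Let $X_{\prec C}$ be the union of the $K_D$ with $D$ preceding $C$. By Lemma \ref{order}, the cone $K_C$ meets $X_{\prec C}$ exactly in $K^{\rho(C)}\simeq L-\rho(C)$ whenever $h(C)\geq\ell_0$.

Suppose that all punctures are $(n-1)$-acyclic over $\Bbbk$. Then attaching $K_C$ creates no relative homology in degrees at most $n$. By induction and passage to direct limits,
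\begin{equation}\label{rel}
H_j(X,X_\ell;\Bbbk)=0\quad\text{and}\quad H_j(X_{\prec C},X_{\ell_0};\Bbbk)=0\qquad\text{for }j\le n .
\end{equation}
As $X$ is contractible, every $X_\ell$ is $(n-1)$-acyclic, and $\Gamma_L$ is of type $\FP_n(\Bbbk)$. If all punctures are $(n-1)$-connected, the same pairs are $n$-connected. Then every $X_\ell$ is $(n-1)$-connected, and $\Gamma_L$ is of type $F_n$.

For the converse, let $j\geq0$ be least such that $\tilde H_j(L-\rho;\Bbbk)\ne0$ for some $\rho$. Given $\ell$, choose $C$ with $\rho(C)=\rho$ and $h(C)\ge\ell$, and let $R$ be its $\rho$-residue. No chamber of $R$ precedes $C$, so
\[
K^\rho\subseteq X_{\prec C}\subseteq X^R .
\]
Lemma \ref{retract} gives $\tilde H_j(X_{\prec C};\Bbbk)\ne0$. By \eqref{rel} with $n=j$, the group $\tilde H_j(X_{\ell_0};\Bbbk)$ maps onto this group, and the map factors through $\tilde H_j(X_\ell;\Bbbk)$. Since $\ell$ is arbitrary, $\Gamma_L$ is not of type $\FP_{j+1}(\Bbbk)$.

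If all punctures are connected and one is not simply connected, the same argument with $\pi_1$ shows that $\Gamma_L$ is not finitely presented. The Hurewicz theorem now gives the converse in (1).
\end{proof}

\section{Cycle extension property}

To restrict arbitrary lattices we need cycles which pass through a prescribed chamber and stay in a cocompact part of $X$. Over the reals the appendix obtains them by counting dimensions. For finite presentability we need integral cycles.

\begin{prop}\label{cycle}
Let $J$ be a full subcomplex of $L$ which is a cycle of length $p\ge4$, and let $q>9p^2+3p$. Let $\Gamma\le\Aut(X)$ be a lattice and $C$ a chamber. There is a $\Z$-valued function $\varphi$ on the chambers such that:
\begin{enumerate}
\item $\varphi(C)=1$, and $\varphi$ sums to zero on every $s$-panel with $s\in J$;
\item the support of $\varphi$ lies in the $J$-residue of $C$ and meets finitely many $\Gamma$-orbits.
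\end{enumerate}
\end{prop}

In this section \emph{panel} means a panel of type in $J$, and a \emph{grid} is a residue whose type is an edge of $J$. Each chamber lies in $p$ panels and $p$ grids. A set $\G$ of chambers defines a bipartite graph $R(\G)$ for each grid $R$. Its vertices are the $2q$ panels in $R$, and its edges are the chambers of $R\cap\G$.

\begin{defn}
The set $\G$ is \emph{robust} if:
\begin{enumerate}
\item every panel meeting $\G$ contains at least two chambers of $\G$;
\item whenever $a,b$ are panels of different types in a grid $R$, every component of $R(\G)$ is connected or empty after $a$ and $b$ are deleted.
\end{enumerate}
\end{defn}

\begin{lem}\label{robust}
There is a robust set $\G$ which contains $C$ and meets finitely many $\Gamma$-orbits.
\end{lem}
\begin{proof}
For a chamber $D$, let $n(D,\G)$ be the number of panels through $D$ that miss $\G$, plus the number of grids $R\ni D$ for which the two panels through $D$ lie in different components of $R(\G)$. This number is at most $2p$, is zero if $D\in\G$, and does not decrease when $\G$ shrinks. Define
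\[
w(D,\G)=\mathbf 1_{D\notin\G}-\frac{n(D,\G)}{3p},\qquad\text{so that}\qquad\tfrac13\mathbf 1_{D\notin\G}\le w(D,\G)\le\mathbf 1_{D\notin\G}.
\]

Let $\mathcal K$ be a finite union of orbits of chambers whose complement has volume less than $1/(3|\Gamma_C|)$. For a $\Gamma$-invariant probability measure $\mu$ on the subsets $\G$ of $\mathcal K$, put
\[
W(\mu)=\sum_{D\in\Gamma\backslash A}\frac{\mathbb E_\mu\,w(D,\G)}{|\Gamma_D|}.
\]
The series converges uniformly, and each term involves finitely many chambers. So $W$ is weak-$*$ continuous and has a minimizer $\mu$. Comparing with the point mass at $\mathcal K$ gives
\[
\frac{\mu(C\notin\G)}{3|\Gamma_C|}\le W(\mu)<\frac1{3|\Gamma_C|}.
\]
Thus $C\in\G$ with positive probability. We use the usual ground state argument from statistical mechanics.

\begin{claim}
Almost surely, $\sum_D\bigl(w(D,\G\setminus B)-w(D,\G)\bigr)\ge0$ for every finite $B\subseteq\G$.
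\end{claim}

The sum has finitely many non-zero terms. Suppose that for some fixed $B$ the event $\mathcal E$, that $B\subseteq\G$ and the sum is negative, has positive probability. Select each $\gamma\in\Gamma$ independently with probability $\eta$. Delete $\gamma B$ from $\G$ for all selected $\gamma$ with $\gamma^{-1}\G\in\mathcal E$. The new law $\mu_\eta$ is invariant.

Let $\Delta_\gamma(D)$ be the change in $w(D,\cdot)$ when only $\gamma$ is selected. Finitely many orbits of $D$ are affected, each $D$ by finitely many $\gamma$. Also $\mathbb E\Delta_\gamma(D)=\mathbb E\Delta_1(\gamma^{-1}D)$. Therefore
\[
W(\mu_\eta)-W(\mu)=\eta\sum_{D\in\Gamma\backslash A}\frac1{|\Gamma_D|}\sum_{\gamma\in\Gamma}\mathbb E\Delta_\gamma(D)+O(\eta^2)
=\eta\sum_{D\in A}\mathbb E\Delta_1(D)+O(\eta^2).
\]
This is negative for small $\eta$, a contradiction. The claim follows.

Fix $\G\ni C$ satisfying the claim. Deleting a finite set $B\subseteq\G$ then increases $\sum_Dn(D,\G)$ by at most $3p|B|$. Put $\delta=q/(3p)$, so that $\delta-1>3p$. If a panel meets $\G$, deleting all its chambers from $\G$ increases the sum by at least $q$. So the panel has at least $\delta$ chambers in $\G$. This proves the first condition of robustness.

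Suppose that a component of $R(\G)$ falls into several pieces when $a$ and $b$ are deleted, and let $U,U'$ be two of them. Each vertex is adjacent to at most one of $a,b$. So the set $B$ of edges from $U$ to $\{a,b\}$ has at most $|U|$ elements. Also, each vertex of $U'$ has at least $\delta-1$ neighbours in $U'$, so $U'$ has at least $\delta-1$ vertices of each type. Deleting $B$ separates $U$ from $U'$. It therefore increases the sum by at least $|U|(\delta-1)>3p|B|$, a contradiction.
\end{proof}

We now prove Proposition \ref{cycle}, by the induction of Lemma \ref{cover}.

\begin{proof}
We may take $C=1$. Let $\G$ be as in Lemma \ref{robust}. Put $\varphi=0$ outside $A_J$ and $\varphi(1)=1$. Suppose that $\varphi$ is defined on $A_J\cap B_j$, is supported in $\G$, and sums to zero on each panel contained in $A_J\cap B_j$. Let $g\in A_J$ have length $j+1$. Then $\In(g)$ is a vertex or an edge of $J$.

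\emph{Case 1.} $\In(g)=\{s\}$. Let $g_0$ be the shortest element of $gA_s$. If $\varphi(g_0)\ne0$, give the value $-\varphi(g_0)$ to one other chamber of $\G$ in this panel. Give the value $0$ to the remaining chambers of the panel.

\emph{Case 2.} $\In(g)$ is an edge. Let $R=gA_{\In(g)}$, let $g_0$ be its shortest element, and let $a,b$ be its two panels through $g_0$. The function $\varphi$ is already defined on $a$ and on $b$, with sum zero on each. The other chambers of $R$ have length $j+1$. We must put integers on the edges of $R(\G)-\{a,b\}$ so that their sum at each vertex $x$ is $-\varphi(x\cap(a\cup b))$.

On a connected bipartite graph this is possible, using a spanning tree, if the prescribed sums have equal totals on the two sides. By robustness each component has the form $U-\{a,b\}$ for a component $U$ of $R(\G)$. On the side consisting of panels that cross $a$, the total is $\varphi(g_0)$ if $a\in U$ and is $0$ otherwise. The same holds for $b$. If $\varphi(g_0)\ne0$, then $g_0\in\G$, so $a\in U$ if and only if $b\in U$. Hence the totals agree.

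The sets of new chambers treated in these cases partition the sphere of radius $j+1$ in $A_J$. Each panel of $A_J$ whose longest elements have length $j+1$ now has sum zero, which completes the induction.
\end{proof}

\section{Finiteness properties of lattices}

\begin{prop}\label{rational}
Let $q>|S|$ and $n\geq1$. If $\tilde H_{n-1}(L-\rho;\Q)\ne0$ for some simplex $\rho$, then no non-uniform lattice of $\Aut(X)$ is of type $\FP_n(\Q)$.
\end{prop}
\begin{proof}
We verify the hypothesis of Theorem \ref{l2}. The cocycle and cycle are the standard ones from the cohomology of buildings (see \cite{DM,DDJO}).

Since $H_n(K,K^\rho;\Q)\ne0$, there are a relative cycle $\zeta$ and a relative cocycle $\alpha$ with $\langle\alpha,\zeta\rangle\ne0$. A simplex $\tau_0\subset\dots\subset\tau_j$ lies in $K^\rho$ exactly when $\tau_0\not\subseteq\rho$. Let $R=A_\rho$. Define $c$ on a simplex $R_0\subset\dots\subset R_n$ to be the value of $\alpha$ on its sequence of types if $R_0\subseteq R$, and to be zero otherwise. On $K_D$ this cochain equals $\alpha$ if $D\in R$, and vanishes if $D\notin R$. So it is a finitely supported cocycle.

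Put $\varphi(g)=(1-q)^{-|g|}$ for $g\in A_{S\setminus\rho}$, and $\varphi=0$ elsewhere. A panel has one shortest chamber and $q-1$ chambers of the next length, so $\varphi$ sums to zero on each $s$-panel with $s\notin\rho$. By $(*)$, $z=\varphi\cdot\zeta$ is a cycle. There are at most $|S|(|S|-1)^{j-1}(q-1)^j$ chambers of length $j\geq1$. As $q>|S|$, the function $\varphi$ is square-summable, and hence so is $z$. Finally $R\cap A_{S\setminus\rho}=\{1\}$, so $\langle c,z\rangle=\langle\alpha,\zeta\rangle\ne0$.
\end{proof}

\begin{prop}\label{presented}
Let $q\ge4^{|S|}$. If a puncture $L-\rho$ is connected and not simply connected, then no non-uniform lattice of $\Aut(X)$ is finitely presented.
\end{prop}
\begin{proof}
Let $J$ be a shortest essential edge loop in $L-\rho$. It is a full subcomplex, and it has length $p\ge4$ because $L$ is flag. Note that $q\geq4^p>9p^2+3p$.

Suppose that $\Gamma$ is a finitely presented non-uniform lattice. Exhaust $X$ by invariant cocompact unions of chambers $X_1\subseteq X_2\subseteq\cdots$. By finite generation we may take them connected, and by Brown's criterion we may assume that $\pi_1(X_1)\to\pi_1(X_2)$ is trivial. Since $\Gamma$ is non-uniform, some $\rho$-residue $R$ has no chamber in $X_2$. Thus $X_2\subseteq X^R$. We may assume that $1\in R$. Let $\Phi:X^R\to L-\rho$ be given by Lemma \ref{retract} and $\varphi$ by Proposition \ref{cycle}, both for $C=1$. Choose $\ell$ so that $X_\ell$ contains the chambers in the support of $\varphi$.

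Let $\zeta$ be the $2$-chain in $K$ which cones off the subdivided loop $J$. By $(*)$, $\varphi\cdot\zeta$ is a cycle. For large $N$ let $z_N=(\mathbf 1_{B_N}\varphi)\cdot\zeta$. Then $\partial z_N$ lies in $X_\ell$, and it leaves every compact set as $N\to\infty$.

Let $X_J$ be spanned by the spherical residues contained in $A_J$. Since $\varphi(1)=1$, the chain $z_N-\zeta_1$ lies in $X_J\cap X^R$, which $\Phi$ maps into $J$. Hence $\Phi_*[\partial z_N]=\Phi_*[\partial\zeta_1]$ generates $H_1(J;\Z)$. Write $\partial z_N$ as a sum of edge loops in its support. Their winding numbers around $J$ add up to $\pm1$. The integers $k$ for which $J^k$ is null-homotopic in $L-\rho$ form a proper subgroup of $\Z$. So one of these loops, $\lambda_N$, has essential image in $L-\rho$.

There is a constant $M$, depending on $\ell$ but not on $N$, such that every edge loop in $X_\ell$ is homotopic, within its $M$-neighbourhood in $X$, to a loop in $X_1$. Indeed, by cocompactness each vertex of $X_\ell$ is within bounded distance of a vertex of $X_1$. Vertices of $X_1$ at bounded distance are joined by paths of bounded length in $X_1$, since there are finitely many orbits of such pairs. Finally, loops of bounded length contract in balls of bounded radius, since $X$ is CAT(0).

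The complement of $X^R$ is bounded, so for large $N$ this homotopy of $\lambda_N$ stays in $X^R$. We obtain a loop in $X_1$ with essential image under $\Phi$. But this loop contracts in $X_2\subseteq X^R$, a contradiction.
\end{proof}

We are now in a position to prove Theorem \ref{main}.

\begin{proof}
In both parts the lattice of Theorem \ref{exist} shows that the condition is sufficient. Necessity in (2) is Proposition \ref{rational}. In (1), if some puncture is disconnected, then no non-uniform lattice is finitely generated, by Proposition \ref{rational} with $n=1$. Otherwise Proposition \ref{presented} applies.
\end{proof}

\subsection{Examples}

In the following examples $q\ge4^{|S|}$.

\subsubsection{Spheres}

If $L$ is a flag PL triangulation of $S^n$, $n\ge1$, then all its punctures other than $L$ are contractible.

\begin{cor}
For such $L$, the $(n+1)$-dimensional building $X(L,q)$ has a non-uniform lattice of type $F_n$, and has none of type $\FP_{n+1}(\Q)$.
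\end{cor}

When $L$ is not a join the building is irreducible, and $\Aut(X)$ is simple \cite{Ca}. So Gandini's bound is attained by irreducible CAT(0) cube complexes in every dimension. The icosahedron and the boundary of the $600$-cell give the hyperbolic buildings whose chambers are the right-angled dodecahedron and $120$-cell. These have non-uniform lattices of type $F_2$ and $F_3$ respectively.

\subsubsection{Tori}

If $L$ is a flag triangulation of the $d$-torus, $d\ge2$, then all punctures are connected and $H_1(L;\Q)\ne0$. The building has dimension $d+1$ and has finitely generated non-uniform lattices, but none is of type $\FP_2(\Q)$. Thus the true bound can be arbitrarily far below the dimension bound.

\subsubsection{Homology spheres}

Let $L$ be a flag triangulation of the Poincar\'e homology sphere with no induced $4$-cycle, which exists by \cite{PS}. Then $X(L,q)$ is Gromov hyperbolic \cite{Me}. All punctures are $2$-acyclic over $\Z$, and $\pi_1(L)\ne1$.

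\begin{cor}
There is a Gromov hyperbolic right-angled building which has a non-uniform lattice of type $\FP_3(\Z)$ but no finitely presented non-uniform lattice.
\end{cor}

\begin{rem}
The bound $4^{|S|}$ is not optimal, but some bound is needed. If $L$ is a $p$-cycle with $p>6q$, then by \cite{MW} every finitely generated subgroup of $\Aut(X)$ acts cocompactly on a quasi-isometrically embedded subcomplex. Since lattices have full limit set, finitely generated lattices are then uniform, although all punctures are connected.
\end{rem}

\begin{rem}
One case of the corresponding question for $F_n$ is left open. Suppose that all punctures are simply connected, and that in the first degree in which some puncture has non-zero reduced integral homology, these homology groups are all torsion. Theorem \ref{exist} still determines the finiteness properties of $\Gamma_L$, but we do not prove that no other non-uniform lattice does better over $\Z$. In all other cases our results show that $\Gamma_L$ is of type $F_n$ whenever some non-uniform lattice is.
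\end{rem}

\appendix
\section{Appendix: An $\ell^2$-obstruction to finiteness properties of lattices}

Gandini's theorem \cite{Ga} uses the unbounded torsion of a non-uniform lattice, and it applies in the top dimension. In this appendix we use the finiteness of the covolume instead, which gives an obstruction in any degree. Detecting the failure of $\FP_n$ deep in the cusps is in the spirit of Bux and Wortman \cite{BW}. Here the required cycles come from von Neumann dimension, so no arithmetic structure is needed.

Let $X$ be a contractible locally finite simplicial complex, and let $G$ be a closed cocompact subgroup of its automorphism group. A lattice $\Gamma\le G$ has finite stabilizers, and $\sum_x1/|\Gamma_x|<\infty$, where $x$ runs over the orbits of simplices.

\begin{thm}\label{l2}
Let $n\ge1$. Suppose that $\langle c,z\rangle\ne0$ for some finitely supported real $n$-cocycle $c$ and some square-summable real $n$-cycle $z$ on $X$. Then no non-uniform lattice of $G$ is of type $\FP_n(\Q)$.
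\end{thm}

Fix a lattice $\Gamma$ and an exhaustion $X_1\subseteq X_2\subseteq\cdots$ by invariant cocompact subcomplexes. Let $\mathcal Z$ be the Hilbert space of square-summable $n$-cycles, and let $\mathcal Z_\ell$ consist of those supported in $X_\ell$.

\begin{lem}\label{dense}
The union of the $\mathcal Z_\ell$ is dense in $\mathcal Z$.
\end{lem}
\begin{proof}
We may complexify. Recall from \cite[Section 1.1]{Lu} that a Hilbert $\Gamma$-module of von Neumann dimension zero is zero, and that $\dim_\Gamma U\le\dim_\Gamma U'$ if there is an injective bounded equivariant map $U\to U'$. The square-summable chains on the orbit of a simplex $x$ form a module of dimension $1/|\Gamma_x|$.

Let $U$ be the orthogonal complement of $\bigcup_\ell\mathcal Z_\ell$ in $\mathcal Z$. For each $\ell$, restriction to the $n$-simplices outside $X_\ell$ is injective on $U$. So $\dim_\Gamma U\le\sum1/|\Gamma_x|$, summed over the orbits of $n$-simplices outside $X_\ell$. The right side tends to zero as $\ell\to\infty$, so $U=0$.
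\end{proof}

We now prove Theorem \ref{l2}.

\begin{proof}
Suppose that $\Gamma$ is non-uniform and of type $\FP_n(\Q)$. As stabilizers are finite, $C_*=C_*(X;\Q)$ is a projective resolution of $\Q$ over $\Q\Gamma$. Let $P_*$ be a projective resolution with $P_n$ finitely generated. There are equivariant chain maps $f:C_*\to P_*$ and $g:P_*\to C_*$, and an equivariant homotopy $H$, such that
\[
\mathrm{id}-gf=\partial H+H\partial .
\]
The finitely generated module $g(P_n)$ lies in $C_n(X_k;\Q)$ for some $k$. Since $\Gamma$ is non-uniform, $X$ has vertices arbitrarily far from $X_k$. Since $G$ is cocompact, we may translate $c$ and $z$ by an element of $G$ so that $c$ vanishes on $X_k$.

Now $c\circ gf=0$ and $c\circ\partial=0$. Hence $c=\delta b$, where $b=c\circ H$ is an $(n-1)$-cochain. For each simplex $x$, the number $b(\gamma x)=c(\gamma Hx)$ is non-zero for only finitely many $\gamma\in\Gamma$, because $c$ and $Hx$ are finitely supported. So the restriction $b_\ell$ of $b$ to $X_\ell$ is finitely supported for every $\ell$. For $z'\in\mathcal Z_\ell$ we get
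\[
\langle c,z'\rangle=\langle\delta b_\ell,z'\rangle=\langle b_\ell,\partial z'\rangle=0 .
\]
By Lemma \ref{dense}, $c$ is orthogonal to all of $\mathcal Z$. This contradicts $\langle c,z\rangle\ne0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ab} P.~Abramenko, \emph{Twin buildings and applications to S-arithmetic groups}, Lecture Notes in Math. 1641, Springer, 1996.
\bibitem{BL} H.~Bass and A.~Lubotzky, \emph{Tree lattices}, Birkh\"auser, 2001.
\bibitem{BB} M.~Bestvina and N.~Brady, Morse theory and finiteness properties of groups, \emph{Invent. Math.} 129 (1997).
\bibitem{Bo} M.~Bourdon, Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow, \emph{Geom. Funct. Anal.} 7 (1997).
\bibitem{Br} K.~S. Brown, Finiteness properties of groups, \emph{J. Pure Appl. Algebra} 44 (1987).
\bibitem{BKW} K.-U. Bux, R.~K\"ohl and S.~Witzel, Higher finiteness properties of reductive arithmetic groups in positive characteristic: the rank theorem, \emph{Ann. of Math.} 177 (2013).
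\bibitem{BW} K.-U. Bux and K.~Wortman, Finiteness properties of arithmetic groups over function fields, \emph{Invent. Math.} 167 (2007).
\bibitem{Ca} P.-E. Caprace, Automorphism groups of right-angled buildings: simplicity and local splittings, \emph{Fund. Math.} 224 (2014).
\bibitem{Da} M.~W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.
\bibitem{DDJO} M.~W. Davis, J.~Dymara, T.~Januszkiewicz and B.~Okun, Weighted $L^2$-cohomology of Coxeter groups, \emph{Geom. Topol.} 11 (2007).
\bibitem{DM} M.~W. Davis and J.~Meier, The topology at infinity of Coxeter groups and buildings, \emph{Comment. Math. Helv.} 77 (2002).
\bibitem{FHT} B.~Farb, G.~C. Hruska and A.~Thomas, Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices, in \emph{Geometry, rigidity, and group actions}, University of Chicago Press, 2011; arXiv:0803.2484.
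\bibitem{Ga} G.~Gandini, Bounding the homological finiteness length, \emph{Bull. London Math. Soc.} 44 (2012); arXiv:1112.3621.
\bibitem{Gr} E.~R. Green, \emph{Graph products of groups}, PhD thesis, University of Leeds, 1990.
\bibitem{HP} F.~Haglund and F.~Paulin, Constructions arborescentes d'immeubles, \emph{Math. Ann.} 325 (2003).
\bibitem{JNW} K.~Jankiewicz, S.~Norin and D.~T. Wise, Virtually fibering right-angled Coxeter groups, \emph{J. Inst. Math. Jussieu} 20 (2021).
\bibitem{La} N.~Lazarovich, On regular CAT(0) cube complexes and the simplicity of automorphism groups of rank-one CAT(0) cube complexes, \emph{Comment. Math. Helv.} 93 (2018).
\bibitem{Lu} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
\bibitem{MW} E.~Mart\'inez-Pedroza and D.~T. Wise, Local quasiconvexity of groups acting on small cancellation complexes, \emph{J. Pure Appl. Algebra} 215 (2011); arXiv:1009.3407.
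\bibitem{Me} J.~Meier, When is the graph product of hyperbolic groups hyperbolic?, \emph{Geom. Dedicata} 61 (1996).
\bibitem{PS} P.~Przytycki and J.~\'Swi\k{a}tkowski, Flag-no-square triangulations and Gromov boundaries in dimension 3, \emph{Groups Geom. Dyn.} 3 (2009).
\bibitem{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.
\bibitem{St} U.~Stuhler, Homological properties of certain arithmetic groups in the function field case, \emph{Invent. Math.} 57 (1980).
\bibitem{TW} A.~Thomas and K.~Wortman, Infinite generation of non-cocompact lattices on right-angled buildings, \emph{Algebr. Geom. Topol.} 11 (2011); arXiv:1009.4235.
\end{thebibliography}

\end{document}
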